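# Stable bundles of small rank with prescribed Chern classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of dimension $n\ge 2$. We show that a class of rank $r\ge n$ in $K_0(X)$ is the class of a slope stable vector bundle as soon as its first Chern class is sufficiently ample compared with the rest of its Chern character. The bound on the rank is sharp. For surfaces this recovers the existence of stable bundles with any large second Chern class. On $\mathbf P^n$ in characteristic zero we also prove a dichotomy in each rank $r\ge n$: an open weighted cone of Chern characters either contains no semistable bundle, or contains an open subcone in which every large class comes from a stable bundle.

---

Let $X$ be a smooth connected projective variety of dimension $n\ge2$ over an algebraically closed field, and let $H$ be an ample divisor. The *degree* of a sheaf $F$ is $\deg F=c_1(F)\cdot H^{n-1}$. A vector bundle $E$ of rank $r$ is *stable* if
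$$\deg F<\tfrac kr\deg E$$
for every subsheaf $F$ of rank $k$ with $0<k<r$. It is *semistable* if the weak inequality holds. This paper is about the following question.

**Problem.** *Which classes in $K_0(X)$ of a given rank are classes of stable vector bundles? In particular, is there a range in which all of them are?*

For surfaces the second question has a classical answer: if the rank $r\ge 2$ and $c_1$ are fixed, every sufficiently large $c_2$ occurs. See Taubes [1984] and Gieseker [1988] for rank two, and Li and Qin [1994] for all ranks. On $\mathbf P^2$, Drézet and Le Potier [1985] answered the first question as well.

In higher dimension, Maruyama [1978] constructed stable bundles of every rank $r\ge n$ with given $c_1$ and unbounded $c_2\cdot H^{n-2}$, without prescribing $c_2,\dots,c_n$. Bohnhorst and Spindler [1992] decided the stability of bundles of rank $n$ and homological dimension one on $\mathbf P^n$. Miró-Roig [1987] studied the Chern classes of stable reflexive sheaves of rank three on $\mathbf P^3$. On threefolds, Bănică and Putinar [1987] realized prescribed Chern classes by bundles that need not be stable, and Douglas, Reinbacher and Yau [2006] conjectured sufficient conditions for the existence of stable sheaves.

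We answer the second question in every dimension and every rank $r\ge n$. Here are two special cases.

**1. Large first Chern class.** Let $\xi\in K_0(X)$ have rank $r\ge n$, and let $\eta\in K_0(X)$ have rank zero and ample determinant. Then $\xi+N\eta$ is the class of a stable bundle for every $N\gg0$. No condition is placed on the higher Chern classes of $\xi$ or $\eta$. For example, $X$ carries stable bundles of rank $n$ with $\operatorname{ch}_2=\dots=\operatorname{ch}_n=0$.

**2. Projective space.** For $r\ge n$ there is an $\varepsilon>0$ such that every topological complex vector bundle of rank $r$ on $\mathbf P^n_{\mathbf C}$ with
$$c_1\ge 1/\varepsilon,\qquad \bigl|c_i-c_1^i/i!\bigr|\le\varepsilon\,c_1^i\quad(2\le i\le n)$$
has a stable algebraic structure.

To state the general results, write $I\subset K_0(X)$ for the group of classes of rank zero.

**Theorem 0.1.** *Let $\Gamma\subset I$ be a finitely generated subgroup. Let $\Sigma\subset\Gamma\otimes\mathbf R$ be a closed cone all of whose nonzero elements have ample first Chern class. Fix $r\ge1$. For all but finitely many $\gamma\in\Gamma$ lying in $\Sigma$, the following are equivalent:*

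a) *$r+\gamma$ is the class of a globally generated stable vector bundle;*

b) *$r+\gamma$ is the class of a vector bundle;*

c) *$r\ge n$.*

The class is prescribed in $K_0(X)$ itself, so the Chern classes are prescribed in the Chow ring. To recover the result for surfaces, take a numerical class with fixed $c_1$ and large $c_2$. Twist it by the least multiple $mH$, $m\ge0$, that makes $\operatorname{ch}_2$ nonnegative. Then $m$ is large and $\operatorname{ch}_2=O(m)$, so the theorem applies.

In Theorem 0.1 the higher components of the Chern character may grow linearly with $c_1$. On many varieties they may grow at their natural rates. Fix norms on the spaces of real numerical cycle classes.

**Theorem 0.2.** *Suppose that $X$ is toric, or abelian, or that the ground field has positive characteristic. Let $r\ge n$ and let $\alpha$ be an ample class. There is an $\varepsilon>0$ with the following property. If $\tau\ge1/\varepsilon$ and $\xi\in K_0(X)$ has rank $r$ and satisfies*
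$$\|c_1(\xi)-\tau\alpha\|\le\varepsilon\tau,\qquad \|\operatorname{ch}_i(\xi)\|\le\varepsilon\tau^i\quad(2\le i\le n),$$
*then some stable vector bundle has the same numerical Chern character as $\xi$.*

This gives the second special case above, because topological bundles of rank at least $n$ on $\mathbf P^n_{\mathbf C}$ are classified by their classes in $K_0(\mathbf P^n)$.

On projective space the same phenomenon occurs near every semistable bundle. Let $\delta_\tau$ be the operator that multiplies classes of codimension $i$ by $\tau^i$. Write $h$ for the hyperplane class and set $V=\bigoplus_{i=1}^n\mathbf Rh^i$. A *weighted cone* is a subset of $V$ preserved by all $\delta_\tau$ with $\tau>0$.

**Theorem 0.3.** *Assume characteristic zero, and let $r\ge n$. Let $U\subset V$ be an open weighted cone that contains $\operatorname{ch}(F)-r$ for some semistable vector bundle $F$ of rank $r$ on $\mathbf P^n$. Then there are a nonempty open set $U'\subset U$ and a number $\tau_0$ with the following property. Every $\xi\in K_0(\mathbf P^n)$ of rank $r$ such that*
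$$\operatorname{ch}(\xi)-r\in\delta_\tau U'\quad\text{for some }\tau\ge\tau_0$$
*is the class of a stable vector bundle.*

Thus a single semistable bundle in $U$ forces a positive proportion of the classes in $U$ to be stable, when classes are counted in the boxes $|\operatorname{ch}_i|\le\tau^i$.

These theorems do not answer the first question of the Problem. We do not find the inequalities that bound the region occupied by stable bundles. Nor do we know whether Theorem 0.2 holds for every variety in characteristic zero.

The proofs treat the Chern classes and the stability separately. In Section 1 we use exterior powers of a tautological bundle to show that the Chern characters of globally generated bundles satisfy no linear inequalities except those on $c_1$. Any error in the higher Chern classes can therefore be corrected at a small cost in degree. In Section 2 we construct bundles that are stable by a wide enough margin to pay this cost. Section 3 combines the two.

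## 1. Classes of globally generated bundles

For a vector bundle $B$ put $\overline B=[B]-\operatorname{rank}B\in I$. The classes $\overline B$ with $B$ globally generated form a submonoid $P\subset I$.

Write $A^i=CH^i(X)\otimes\mathbf Q$. The Chern character identifies $I\otimes\mathbf Q$ with $\bigoplus_{i\ge1}A^i$; see Fulton [1998, Example 15.2.16].

Fix a very ample line bundle $\mathcal O(1)$, with first Chern class $h$, and $n+1$ sections of it without common zeros. For $d\ge1$ their $d$-th powers define a globally generated bundle
$$Q_d=\operatorname{coker}\bigl(\mathcal O(-d)\to\mathcal O^{n+1}\bigr).$$
It is a pullback of the tautological quotient bundle $Q$ on $\mathbf P^n$. If we define rational numbers $a_{k,i}$ by $\operatorname{ch}_i(\wedge^kQ)=a_{k,i}h^i$ on $\mathbf P^n$, then on $X$ we have
$$\operatorname{ch}_i(\wedge^kQ_d)=a_{k,i}\,d^ih^i.$$

**Lemma 1.1.** *For each $i$ with $2\le i\le n$ there is a $k$ with $a_{k,i}<0$.*

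*Proof.* The tautological sequence on $\mathbf P^n$ gives
$$(1+ye^{-h})\sum_k\operatorname{ch}(\wedge^kQ)\,y^k=(1+y)^{n+1}.$$
Substitute $y=e^{-x}$ with $x$ real, and put $g(x)=1/(1+e^{-x})$. Then $1/(1+ye^{-h})=g(x+h)$, so
$$\sum_ka_{k,i}\,y^k=(1+y)^{n+1}g^{(i)}(x)/i!.$$
For $i\ge2$ the function $g^{(i-1)}$ is not identically zero and tends to zero at both $\pm\infty$. Hence $g^{(i)}$ takes a negative value. Since $y>0$, some $a_{k,i}$ is negative. ∎

**Lemma 1.2.** *Every element of $I$ has the form $\overline F$ for a nonzero vector bundle $F$.*

*Proof.* These classes form a monoid that generates $I$ as a group, so it suffices to find inverses. Given $F$, choose an exact sequence
$$0\to F'\to\mathcal O(-c)^a\to F\to0$$
with $c\ge1$. Then $-\overline F=\overline{F'}+a\,\overline{Q_c}$. ∎

The next result is the main point of this section. The twisting argument in its proof is in the spirit of the study of the pliant cone by Fulger and Lehmann [2017].

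**Proposition 1.3.** *An additive map $\ell:I\to\mathbf R$ that is nonnegative on $P$ factors through the first Chern class.*

*Proof.* Regard $\ell$ as a $\mathbf Q$-linear map on $\bigoplus_{i\ge1}A^i$. We may assume $\ell\ne0$. Let $i$ be the largest index with $\ell(A^i)\ne0$, and suppose that $i\ge2$.

Apply $\ell$ to the classes of $\mathcal O(d)$ and $\wedge^kQ_d$, and let $d\to\infty$. We get $\ell(h^i)\ge0$ and $a_{k,i}\,\ell(h^i)\ge0$ for every $k$. By Lemma 1.1,
$$\ell(h^i)=0.\tag{1}$$

For a bundle $F$ of rank $\rho\ge1$, let $s_j(F)$ be the complete symmetric function of degree $j$ in its Chern roots $x_1,\dots,x_\rho$. If $|\beta|=j$, the coefficient of $x^\beta$ in $\operatorname{ch}_j(\operatorname{Sym}^aF)$ is
$$\sum_{|\nu|=a}\frac{\nu^\beta}{\beta!}=\frac{a^{j+\rho-1}}{(j+\rho-1)!}+O(a^{j+\rho-2}).$$
If $F$ is globally generated, so is $\operatorname{Sym}^aF$. Letting $a\to\infty$ gives
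$$\ell(s_i(F))\ge0\quad\text{for every globally generated }F.\tag{2}$$

Let $j\le i$ be the least index with $\ell(h^{i-j}A^j)\ne0$. By (1) we have $j\ge1$. For any bundle $F$ of rank $\rho\ge 1$,
$$s_i(F(c))=\sum_{m=0}^i\binom{\rho+i-1}{i-m}c^{\,i-m}h^{i-m}s_m(F).$$
The terms with $m<j$ are killed by $\ell$, and $F(c)$ is globally generated for $c\gg0$. So (2) implies
$$\ell(h^{i-j}s_j(F))\ge0\quad\text{for every }F.\tag{3}$$

Choose $z\in A^j$ with $\ell(h^{i-j}z)<0$. After replacing $z$ by a positive multiple, Lemma 1.2 gives a bundle $F$ with $\operatorname{ch}(\overline F)=z$. Newton's identities give $s_j(F)=(j-1)!\,z$. This contradicts (3). ∎

To turn Proposition 1.3 into an existence statement we need an interior point of $P$.

**Lemma 1.4.** *Put $t=[\mathcal O(1)]$ and $u=\sum_{j=1}^n(t^j-1)\in P$. For every $\gamma\in I$ there is an integer $M\ge0$ with $\gamma+Mu\in P$.*

*Proof.* Since $(t-1)^{n+1}=0$, the ring $\mathbf Z[t,t^{-1}]\subset K_0(X)$ is spanned by any $n+1$ consecutive powers of $t$. Its rank zero part $J$ is therefore spanned by the classes $t^j-1$, $1\le j\le n$. The assertion is clear for $\gamma\in J$, so it suffices to prove that $I=P+J$.

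Write $\gamma=\overline F$. For $c\gg0$,
$$\gamma t^c=\overline{F(c)}-(\operatorname{rank}F)(t^c-1)\in P+J.$$
The same holds for $-\gamma$. Now $1$ is an integral combination of $t^c,\dots,t^{c+n}$, and $P+J$ is a monoid. Hence $\gamma\in P+J$. ∎

**Theorem 1.5.** *If $\eta\in I$ has ample determinant and $\gamma\in I$ is arbitrary, then $\gamma+N\eta\in P$ for all $N\gg0$.*

*Proof.* For $\beta\in I$ define
$$p(\beta)=\inf\{M/m:\ M\in\mathbf Z,\ m\in\mathbf Z_{>0},\ Mu-m\beta\in P\}.$$
The set is nonempty by Lemma 1.4. It is bounded below because elements of $P$ have nonnegative degree and $\deg u>0$. The function $p$ is subadditive and homogeneous for positive integers, so it extends to a sublinear function on $I\otimes\mathbf Q$.

By the Hahn–Banach theorem there is a $\mathbf Q$-linear map $\ell:I\otimes\mathbf Q\to\mathbf R$ with $\ell\le p$ and $\ell(-\eta)=p(-\eta)$. For $\beta\in P$ we have $p(-\beta)\le0$, so $\ell(\beta)\ge0$. Also $p(-u)\le-1$, so $\ell(u)\ge1$.

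By Proposition 1.3, $\ell$ factors through $c_1$. It is nonnegative on classes with ample determinant, because a power of an ample line bundle is globally generated. Since $m\eta-u$ has ample determinant for $m\gg0$, we get $\ell(\eta)>0$.

Thus $p(-\eta)<0$, and so $m\eta-u\in P$ for some $m\ge1$. In particular $m\eta\in P$. Apply Lemma 1.4 to the finitely many classes $\gamma+s\eta$ with $0\le s<m$. It follows that $\gamma+(s+Mm)\eta\in P$ for all large $M$. ∎

**Corollary 1.6.** *Let $\Gamma\subset I$ be finitely generated. Suppose that $\gamma_j\in\Gamma$, that $\tau_j\to\infty$, and that $\gamma_j/\tau_j$ converges in $\Gamma\otimes\mathbf R$ to a class $\eta$ with $c_1(\eta)$ ample. Then $\gamma_j\in P$ for $j\gg0$.*

*Proof.* Ampleness is an open condition. So $\eta$ is interior to a cone spanned by elements $\eta_1,\dots,\eta_s\in\Gamma$ with ample determinants. By Theorem 1.5 we may replace them by multiples and assume that $\eta_i\in P$.

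For large $j$ we can write
$$\gamma_j=\gamma_j^0+\sum_iN_{ij}\eta_i,$$
where the $N_{ij}$ are nonnegative integers and the $\gamma_j^0$ range over a finite set. Moreover $\max_iN_{ij}\to\infty$. Theorem 1.5 shows that $\gamma_j^0+N_{ij}\eta_i\in P$ for an index $i$ attaining the maximum, once $j$ is large. The other summands lie in $P$. ∎

### Varieties with a scaling endomorphism

Let $\Lambda$ be the lattice of numerical Chern characters of elements of $I$, and let $P_{\rm num}\subset\Lambda$ be the image of $P$. By lifting a basis of $\Lambda$ to $I$, we see that Corollary 1.6 also holds for $\Lambda$ and $P_{\rm num}$.

We say that $X$ *admits a scaling* if there are an endomorphism $\varphi$ of the scheme $X$ and an integer $q\ge2$ such that
$$\operatorname{ch}(\varphi^*B)=\delta_q\operatorname{ch}(B)$$
numerically, for every vector bundle $B$. The varieties of Theorem 0.2 all admit one:

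- on a toric variety, use the squaring map, with $q=2$;
- on an abelian variety, use multiplication by $2$, with $q=4$;
- in characteristic $p$, use the absolute Frobenius, with $q=p$.

**Proposition 1.7.** *Suppose that $X$ admits a scaling. Let $\gamma_j\in\Lambda$ and $\tau_j\to\infty$, and suppose that $\delta_{1/\tau_j}\gamma_j$ converges to an ample divisor class $\alpha$. Then $\gamma_j\in P_{\rm num}$ for $j\gg0$.*

*Proof.* The operator $\Phi=\delta_q$ preserves $\Lambda$ and $P_{\rm num}$. By Lemma 1.4 the monoid $P_{\rm num}$ generates $\Lambda$ as a group, so it maps onto the finite group $\Lambda/\Phi\Lambda$. Choose a set $\mathcal D\subset P_{\rm num}$ of representatives.

For each $m\ge0$, any $\gamma\in\Lambda$ has an expansion
$$\gamma=d_0+\Phi d_1+\dots+\Phi^{m-1}d_{m-1}+\Phi^m\gamma',\qquad d_l\in\mathcal D,\ \gamma'\in\Lambda.$$
Since $\Phi^{-1}$ is a contraction, $\gamma'-\Phi^{-m}\gamma$ is bounded independently of $\gamma$ and $m$. If $\gamma'\in P_{\rm num}$, then $\gamma\in P_{\rm num}$.

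Write $\delta_{1/\tau_j}\gamma_j=\alpha+e_j$, so that $e_j\to0$. Choose $m_j\ge0$ so that $\sigma_j=\tau_j/q^{m_j}$ tends to infinity slowly enough that $\sigma_j^{n-1}\|e_j\|\to0$. The corresponding remainders satisfy
$$\gamma_j'=\delta_{\sigma_j}(\alpha+e_j)+O(1)=\sigma_j\alpha+o(\sigma_j).$$
By Corollary 1.6, $\gamma'_j\in P_{\rm num}$ for large $j$. ∎

## 2. Bundles that are stable by a wide margin

The *margin* of a vector bundle $E$ of rank $r\ge2$ is
$$\operatorname{mar}(E)=\min_F\Bigl(\frac{\operatorname{rank}F}{r}\deg E-\deg F\Bigr),$$
where $F$ runs over the subsheaves with $0<\operatorname{rank}F<r$. Thus $E$ is stable exactly when its margin is positive. The next lemma combines Serre's argument on general sections with an estimate of degrees.

**Lemma 2.1.** *Let $E_0$ be a globally generated bundle of rank $r\ge n$. If $\gamma\in P$ and $\deg\gamma<\operatorname{mar}(E_0)$, then $[E_0]+\gamma$ is the class of a globally generated stable bundle.*

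*Proof.* Write $\gamma=\overline B$ with $B$ globally generated of rank $\rho$. At any given point of $X$, the maps $\mathcal O^\rho\to E_0\oplus B$ that drop rank form a set of codimension $r+1>n$. So a general map is injective on every fiber, and its cokernel $E$ is a globally generated bundle of class $[E_0]+\gamma$.

For a general map the component $\mathcal O^\rho\to B$ is generically an isomorphism. Its cokernel $T$ is a torsion sheaf of degree $\deg\gamma\ge0$, and there is an exact sequence
$$0\to E_0\to E\to T\to0.$$
If $F\subset E$ has rank $k$ with $0<k<r$, then
$$\deg F\le\deg(F\cap E_0)+\deg\gamma<\tfrac kr\deg E_0\le\tfrac kr\deg E.\qquad∎$$

### Cokernels of Sylvester matrices

Fix $r\ge n$. For an ample real class $L$ put
$$\vartheta(L)=\max\{\vartheta:\ H-\vartheta L\text{ is nef}\},\qquad g(L)=\frac{\vartheta(L)\,L^2\cdot H^{n-2}}{r^2}.$$
The function $g$ is positive, continuous, and homogeneous of degree one on the ample cone.

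The bundles in the next proposition are pullbacks of those of Schwarzenberger [1961], [1964]. We study them through the multiplication map for binary forms, a finite map also used by Eisenbud and Schreyer [2009] to construct bundles on projective space.

**Proposition 2.2.** *Let $L$ be very ample and let $N\ge1$. There is a globally generated bundle $E_N$ of class $r+N(1-[L^{-1}])$ with*
$$\operatorname{mar}(E_N)\ge Ng(L)-r\deg L.$$

*Proof.* Let $S_d$ be the space of binary forms of degree $d$, and write $\mathbf P^d$ for the space of lines in $S_d$. A nowhere vanishing $f\in H^0(L)\otimes S_r$ defines a morphism $X\to\mathbf P^r$ and a bundle
$$E_N=\operatorname{coker}\bigl(f:L^{-1}\otimes S_{N-1}\to\mathcal O\otimes S_{N+r-1}\bigr).$$
It is globally generated and has the stated class.

For $0<k<r$, multiplication of forms is a finite flat map $\mu:\mathbf P^k\times\mathbf P^{r-k}\to\mathbf P^r$. It is étale over the forms with distinct roots. Let $\pi:Y\to X$ be its pullback to $X$.

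*We can choose $f$ so that $Y$ is integral for every $k$.* Fix $x_0\in X$ and a form $f_0\in L_{x_0}\otimes S_r$ with distinct roots. Let $\mathcal A$ be the affine space of those $f$ with $f(x_0)=f_0$. For $x\ne x_0$, evaluation $\mathcal A\to L_x\otimes S_r$ is surjective. Since $r+1>n$, a general $f\in\mathcal A$ vanishes nowhere. Consider
$$\mathcal Y=\{(f,x,b)\in\mathcal A\times X\times\mathbf P^k:\ f(x)\ne0,\ b\text{ divides }f(x)\}.$$
This scheme is finite and flat over an open subset of $\mathcal A\times X$. Its part with $x\ne x_0$ is open in an affine bundle over $(X\setminus\{x_0\})\times\mathbf P^k$. Hence $\mathcal Y$ is integral.

A factor $b_0$ of $f_0$ of degree $k$ gives a section $f\mapsto(f,x_0,b_0)$ of $\mathcal Y\to\mathcal A$, and the projection is smooth along this section. So the generic fiber is integral and has a smooth rational point. It is therefore geometrically integral, and the general closed fiber is integral by constructibility. Fix such an $f$.

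*The margin.* Let $a$ be the pullback to $Y$ of the hyperplane class of $\mathbf P^k$. Reduction modulo the factor of degree $k$ gives a surjection
$$\pi^*E_N\to G=\operatorname{coker}\bigl(\mathcal O(-a)\otimes S_{N+r-1-k}\to\m\mathcal O\otimes S_{N+r-1}\bigr).$$
Here $G$ has rank $k$ and $c_1(G)=N'a$, where $N'=N+r-k$.

Let $F\subset E_N$ have rank $k$. At a general point $x$, the fiber of $E_N$ is the direct sum of $r$ lines indexed by the roots of $f(x)$. The fibers of $G$ at the points of $\pi^{-1}(x)$ are all its coordinate quotients of dimension $k$. The fiber of $F$ maps isomorphically to at least one of them. So $\pi^*\det F\to\det G$ is nonzero. As $Y$ is integral, the class
$$N'a-\pi^*c_1(F)$$
is effective or zero.

The map $\mu$ sends the $j$-th power of the hyperplane class of $\mathbf P^k$ to $\binom{r-j}{k-j}$ times the $j$-th power of the hyperplane class of $\mathbf P^r$. By base change (Fulton [1998, Theorem 6.2]), with $e=\binom rk$,
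$$\pi_*1=e,\qquad\pi_*a=e\,\frac kr\,L,\qquad\pi_*a^2=e\,\frac{k(k-1)}{r(r-1)}\,L^2.$$

Write $H=\vartheta L+A$ with $\vartheta=\vartheta(L)$ and $A$ nef. Intersect the effective class above with the products of nef classes $\pi^*(A\cdot H^{n-2})$ and $a\cdot\pi^*H^{n-2}$. This gives
$$c_1(F)\cdot A\cdot H^{n-2}\le N'\,\frac kr\,L\cdot A\cdot H^{n-2},$$
$$c_1(F)\cdot L\cdot H^{n-2}\le N'\,\frac{k-1}{r-1}\,L^2\cdot H^{n-2}.$$
Add $\vartheta$ times the second inequality to the first. Since $\frac kr-\frac{k-1}{r-1}\ge\frac1{r^2}$ and $N\le N'\le N+r$, we obtain
$$\deg F\le N'\Bigl(\frac kr\deg L-g(L)\Bigr)\le\frac kr\deg E_N+r\deg L-Ng(L).\qquad∎$$

### Elementary transforms of pullbacks

For Theorem 0.3 we use elementary transformations, as Maruyama [1978] did. The point is that the estimate is uniform under pullback. Let $\varphi_d:\mathbf P^n\to\mathbf P^n$ raise the coordinates to the $d$-th power, and take $H=h$.

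**Proposition 2.3.** *Assume characteristic zero, and let $r\ge n$. There is a number $\kappa_0>0$, depending only on $n$ and $r$, with the following property. Let $F$ be a semistable bundle of rank $r$ on $\mathbf P^n$ with $F(-1)$ globally generated. If $2\le m\le\kappa_0d$, then there is a globally generated bundle $E$ with*
$$[E]=[\varphi_d^*F]+[\mathcal O(m)]-1,\qquad\operatorname{mar}(E)\ge m/r.$$

*Proof.* Put $F_d=\varphi_d^*F$ and $\lambda=(\deg F_d)/r$. The bundle $F_d$ is semistable (Huybrechts and Lehn [2010, Lemma 3.2.2]), and $F_d(-d)$ is globally generated.

Let $D=\{f=0\}$ be a smooth hypersurface of degree $m$. A general $s\in H^0(F_d)$ vanishes nowhere on $D$, so
$$E=\operatorname{coker}\bigl((s,f):\mathcal O\to F_d\oplus\mathcal O(m)\bigr)$$
is a globally generated bundle of the stated class. It fits into an exact sequence
$$0\to F_d\to E\to\mathcal O_D(m)\to0.$$

For $0<k<r$ put
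$$b_k=\lceil k\lambda\rceil-m,\qquad V_k=(\wedge^kF_d)(-b_k).$$
We claim that, for small $\kappa_0$ and general $s$,
$$w\in H^0(V_k),\ \ w|_D\ne0\quad\Longrightarrow\quad(w\wedge s)|_D\ne0.\tag{4}$$

By the Grauert–Mülich–Spindler theorem (Okonek, Schneider and Spindler [1980, Chapter II, §2.1]), consecutive degrees in the splitting of $F_d$ on a general line differ by at most one. So all the splitting degrees of $V_k$ on that line are at most $m+r^2$. Apply the inequality
$$h^0(G)\le\sum_{j\ge0}h^0\bigl(G|_{\text{hyperplane}}(-j)\bigr)$$
along a flag of linear spaces containing the line. We get
$$h^0(V_k)\le2^r\binom{m+r^2+n}{n}\le C\,m^n,\qquad C=C(n,r).$$

Now fix $w$ with $w|_D\ne0$. Since $k<r$ and $F_d(-d)$ is globally generated, there is an $s_0\in H^0(F_d(-d))$ with $(w\wedge s_0)|_D\ne0$. Multiplying $s_0$ by forms of degree $d$ shows that the equation $(w\wedge s)|_D=0$ imposes at least
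$$h^0(\mathcal O_D(d))\ge\frac{m\,(d/2)^{n-1}}{(n-1)!}$$
linear conditions on $s$, provided that $m\le d/2$. For small $\kappa_0$ this number exceeds $Cm^n$. Counting the dimension of the set of pairs $(w,s)$ proves (4).

Let $G\subset E$ be a saturated subsheaf of rank $k$. Then $W=G\cap F_d$ is saturated in $F_d$. If $G=W$, then $\deg G\le k\lambda$ by semistability.

Otherwise $G/W$ is a nonzero subsheaf of $\mathcal O_D(m)$, so $\deg G=\deg W+m$. At the generic point of $D$, the sheaf $E$ is obtained from $F_d$ by adjoining $s/f$. There $G$ contains an element $v+s/f$ with $v\in F_d$, and so $fv+s\in W$. The map $\det W\to\wedge^kF_d$ is therefore nonzero on $D$, while its wedge product with $s$ vanishes on $D$.

If $\deg W\ge b_k$, we could multiply this map by a power of a linear form to obtain a section of $V_k$ violating (4). Hence $\deg W\le b_k-1$, and $\deg G<k\lambda$.

In both cases $\deg G\le k\lambda=\frac kr\deg E-\frac{km}r$. ∎

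## 3. Proofs of the main theorems

*Proof of Theorem 0.1.* Suppose that there are infinitely many exceptions $\gamma_j$. Choose a norm on $\Gamma\otimes\mathbf R$ and put $\tau_j=\|\gamma_j\|$. After passing to a subsequence we have $\tau_j\to\infty$ and $\gamma_j/\tau_j\to\eta$, where $\alpha=c_1(\eta)$ is ample.

Every component of $\operatorname{ch}(\gamma_j)$ is $O(\tau_j)$. Newton's identities then give
$$\tau_j^{-n}\int_Xc_n(\gamma_j)\longrightarrow\alpha^n/n!>0.$$
So b) implies c) for large $j$. Clearly a) implies b). We will reach a contradiction by showing that c) implies a) for large $j$.

Choose a rational ample class $\beta$ such that
$$\alpha-\beta\text{ is ample}\qquad\text{and}\qquad\deg(\alpha-\beta)<g(\beta).\tag{5}$$
This is possible because $(1-\epsilon)\alpha$ satisfies these open conditions for small $\epsilon>0$. Write $\beta=L/m$ with $L$ very ample, and put
$$N_j=\lfloor\tau_j/m\rfloor,\qquad\gamma_j'=\gamma_j-N_j(1-[L^{-1}]).$$

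The $\gamma_j'$ lie in a finitely generated subgroup of $I$, and $\gamma_j'/\tau_j$ converges to a class with first Chern class $\alpha-\beta$. By Corollary 1.6, $\gamma_j'\in P$ for large $j$. For the bundles of Proposition 2.2, condition (5) gives
$$\lim\frac{\deg\gamma_j'}{\tau_j}=\deg(\alpha-\beta)<g(\beta)\le\liminf\frac{\operatorname{mar}(E_{N_j})}{\tau_j}.$$
By Lemma 2.1, the class $r+\gamma_j=[E_{N_j}]+\gamma_j'$ is that of a globally generated stable bundle for large $j$. ∎

*Proof of Theorem 0.2.* If no $\varepsilon$ works, then there are $\gamma_j\in\Lambda$ and $\tau_j\to\infty$ such that $\delta_{1/\tau_j}\gamma_j\to\alpha$, while no $r+\gamma_j$ is the numerical Chern character of a stable bundle.

Choose $\beta$, $L$ and $N_j$ as in the preceding proof, and put
$$\gamma'_j=\gamma_j-N_j(1-e^{-L})\in\Lambda.$$
The higher components of the subtracted term are $O(\tau_j)$, so $\delta_{1/\tau_j}\gamma_j'\to\alpha-\beta$. By Proposition 1.7, $\gamma_j'$ lifts to $P$ for large $j$. The same comparison of degrees allows us to apply Lemma 2.1, which gives a contradiction. ∎

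*Proof of Theorem 0.3.* On $\mathbf P^n$ we identify $I$ with the lattice $\Lambda\subset V$. Call a point $v\in V$ *good* if it has the following property: whenever $\gamma_j\in\Lambda$, $\tau_j\to\infty$ and $\delta_{1/\tau_j}\gamma_j\to v$, the class $r+\gamma_j$ is that of a stable bundle for $j\gg0$.

A good point of $U$ has a neighborhood $U'$ as in the theorem, since otherwise we could choose a sequence of exceptions converging to it. So it suffices to show that $\operatorname{ch}(F)-r$ is a limit of good points.

For an integer $c$, the homeomorphism
$$v\mapsto(r+v)e^{ch}-r$$
and its inverse preserve the set of good points. To see this, twist the $j$-th class by $\mathcal O(\pm\lfloor c\tau_j\rfloor)$. We may therefore assume that $F(-1)$ is globally generated.

For $0<\kappa<\kappa_0$ put
$$v_\kappa=\operatorname{ch}(F)-r+(e^{\kappa h}-1)+\frac{\kappa}{2r}\,h.$$
These points tend to $\operatorname{ch}(F)-r$ as $\kappa\to0$. We claim that they are good.

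Suppose that $\delta_{1/\tau_j}\gamma_j\to v_\kappa$. Put $d_j=\lfloor\tau_j\rfloor$ and $m_j=\lfloor\kappa d_j\rfloor$. For large $j$, Proposition 2.3 gives globally generated bundles $E_j$ with
$$\operatorname{ch}(E_j)=\delta_{d_j}\operatorname{ch}(F)+e^{m_jh}-1,\qquad\operatorname{mar}(E_j)\ge m_j/r.$$
The classes $\gamma_j'=r+\gamma_j-[E_j]$ satisfy
$$\delta_{1/\tau_j}\gamma_j'\longrightarrow\frac{\kappa}{2r}\,h.$$
By Proposition 1.7 they lie in $P$ for large $j$. Their degrees are asymptotic to $\kappa\tau_j/2r$, and so are eventually less than $m_j/r$. Lemma 2.1 now shows that $r+\gamma_j$ is the class of a stable bundle. ∎
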